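\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Sharp density theorems for simultaneous sampling and interpolation in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In several complex variables the Beurling--Landau density conditions for sampling and interpolation are necessary but not sufficient. We prove that the strict density conditions become sufficient after an arbitrarily small perturbation of the points, and that one perturbation serves any finite collection of positive line bundles. We also show that almost every lattice of covolume less than one generates a Gaussian Gabor frame, in every dimension. Finally, we prove Hultgren's conjecture on mutual Fekete sequences, and show that maximizers of products of Vandermonde determinants converge to his equilibrium measure.
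\end{abstract}

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n$, with a fixed Hermitian metric used to measure distances and volumes. Let $L$ be a line bundle with a smooth metric of positive curvature $\omega\in c_1(L)$. In \cite{H1}, Hultgren attached extremal potentials and an equilibrium measure to a collection of Kähler classes. His motivation, pursued in \cite{H2}, was to find points from which sections of several line bundles can all be recovered stably. In this paper we determine, up to arbitrarily small perturbations and a borderline case, how such points can be distributed. To our knowledge the answer is new already for one line bundle.

As in \cite{H2}, we allow $L=cL'$ with $c>0$ real, in which case $kL$ stands for $\lfloor ck\rfloor L'$. This makes it possible to normalize volumes and has no effect on the proofs. An \emph{array} is a sequence $\Lambda=(\Lambda_k)$ of finite families of points in $X$.

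\begin{definition}
An array is \emph{sampling} for $L$ if there is $C$ such that, for all large $k$ and all $s\in H^0(X,kL)$,
$$ C^{-1}\|s\|_{L^2}^2\le k^{-n}\sum_{\lambda\in\Lambda_k}|s(\lambda)|^2\le C\|s\|_{L^2}^2. $$
It is \emph{interpolating} for $L$ if there is $C$ such that, for all large $k$, any values $v_\lambda\in (kL)_\lambda$, $\lambda\in\Lambda_k$, are attained by a section with $\|s\|_{L^2}^2\le Ck^{-n}\sum|v_\lambda|^2$.
\end{definition}

\begin{definition}
The \emph{lower density} of $\Lambda$ is
$$ D^-_L(\Lambda)=\liminf_{r\to\infty}\,\liminf_{k\to\infty}\,\inf_{x\in X}\frac{\#\big(\Lambda_k\cap B(x,r/\sqrt k)\big)}{k^n\int_{B(x,r/\sqrt k)}\omega^n/n!}. $$
The \emph{upper density} $D_L^+(\Lambda)$ is defined with $\limsup$ and $\sup$. A \emph{$\delta$-perturbation} of $\Lambda$ is obtained by moving each point of $\Lambda_k$ a distance at most $\delta/\sqrt k$.
\end{definition}

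These notions have a flat counterpart. There $X=\C^n$, $k=1$, and $H^0(X,kL)$ is replaced by the Fock space of entire functions with $\int|f|^2e^{-A}<\infty$, for a positive definite Hermitian form $A$. An array is then a single family of points, and $\omega^n/n!=\pi^{-n}\det A\,dV$. In both settings perturbations do not change the densities.

In the Fock space on $\C$, a separated set is sampling if and only if $D^->1$, and interpolating if and only if $D^+<1$ \cite{Ly,S,SW}; see also \cite{BO}. In higher dimensions the inequalities $D^-\ge1$ and $D^+\le1$ remain necessary, by Lindholm \cite{Li} in the flat case and by Lev and Ortega-Cerdà \cite{LO} in the compact case. In the flat case the strict inequalities are necessary \cite{GHOR}. They are not sufficient, as the product of a sparse lattice and a dense lattice in $\C$ shows. The papers \cite{LO,GHOR} use Fekete points to construct particular sampling and interpolating sets of nearly critical density. These sets are tied to one line bundle. Our main result says that such sets exist next to \emph{every} set of the right density.

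\begin{theorem}\label{thm:Main}
Let $L_1,\ldots,L_m$ be positive Hermitian line bundles on $X$, and let $\Lambda$ be an array of finite upper density. For every $\delta>0$ there is a $\delta$-perturbation of $\Lambda$ which is
\begin{enumerate}[(i)]
\item sampling for every $L_j$ with $D^-_{L_j}(\Lambda)>1$, and
\item interpolating for every $L_j$ with $D^+_{L_j}(\Lambda)<1$.
\end{enumerate}
The same holds for any finite collection of Fock spaces on $\C^n$.
\end{theorem}

Together with the strict inequalities of \cite{GHOR}, this extends the one-variable characterization to all dimensions in the following form.

\begin{corollary}\label{cor:Flat}
A family $\Lambda$ in $\C^n$ of finite upper density has arbitrarily small perturbations which are sampling for a given Fock space if and only if $D^-(\Lambda)>1$. It has arbitrarily small perturbations which are interpolating if and only if $D^+(\Lambda)<1$.
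\end{corollary}

Theorem~\ref{thm:Main} also gives the exact cost of working with several line bundles at once. Write $\omega_j$ for the curvature of $L_j$.

\begin{corollary}\label{cor:Count}
The infimum of $\limsup k^{-n}\#\Lambda_k$ over arrays which are sampling for all the $L_j$ is $\frac1{n!}\int_X\max_j\omega_j^n$. The supremum of $\liminf k^{-n}\#\Lambda_k$ over arrays which are interpolating for all the $L_j$ is $\frac1{n!}\int_X\min_j\omega_j^n$.
\end{corollary}

The two numbers agree exactly when $\omega_1^n=\cdots=\omega_m^n$. This is the system of Monge--Ampère equations on which \cite{H1} is built. In that case $m$ line bundles require asymptotically no more points than one.

We next turn to lattices, where the points cannot be moved independently. For $(x,\xi)\in\R^{2n}$ put $W(x,\xi)g(t)=e^{2\pi i\xi\cdot t}g(t-x)$, and let $g(t)=e^{-\pi|t|^2}$. The Bargmann transform identifies $\R^{2n}$ with $\C^n$ so that the Gabor system $\{W(\gamma)g\}_{\gamma\in\Gamma}$ is a frame for $L^2(\R^n)$ when $\Gamma$ is sampling, and a Riesz sequence when $\Gamma$ is interpolating. The critical covolume is $1$.

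\begin{theorem}\label{thm:Lattice}
Let $n\ge1$ and $v>0$. For Haar-almost every lattice $\Gamma\subset\R^{2n}$ of covolume $v$, the Gaussian Gabor system over $\Gamma$ is a frame if $v<1$ and a Riesz sequence if $v>1$.
\end{theorem}

The threshold $1$ is optimal, and for $n\ge2$ there are exceptional lattices \cite{GL}. The closest earlier result we know is due to Luef and Wang \cite{LW}, who obtained frames for almost all lattices of covolume less than $n!/n^n$.

Our last result allows weights which are merely continuous. Assume $L_1^n=\cdots=L_m^n$. Let $N_j=\dim H^0(X,kL_j)$ and $N=\max_j N_j$, so that $N_j/N\to1$. For $P=(x_1,\ldots,x_N)\in X^N$, let $\delta_P=\frac1N\sum\delta_{x_l}$ and
$$ V_j(P)=\frac1{kN}\log\big|\det\big(s_i(x_l)\big)_{i,l\le N_j}\big|^2, $$
where $(s_i)$ is a basis of $H^0(X,kL_j)$. A sequence $(P_k)$ is \emph{asymptotically Fekete} for $(L_j,\psi)$, $\psi\in C(X)$, if it maximizes $V_j(P)-\int\psi\,\delta_P$ up to $o(1)$. By \cite{BBWN}, $\delta_{P_k}$ then converges to the equilibrium measure of $(\omega_j,\psi)$. We normalize all equilibrium measures to have mass one, and use $dd^c=\frac i{2\pi}\partial\bar\partial$.

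\begin{theorem}\label{thm:Fekete}
Let $L_1,\ldots,L_m$ be as above.
\begin{enumerate}[(i)]
\item Let $\psi_1,\ldots,\psi_m\in C(X)$. There is a sequence which is asymptotically Fekete for every $(L_j,\psi_j)$ if and only if the $m$ equilibrium measures coincide.
\item Let $\phi\in C(X)$ and $t_1,\ldots,t_m>0$. If $P_k$ maximizes $\sum_jt_jV_j(P)-\int\phi\,\delta_P$ up to $o(1)$, then $\delta_{P_k}$ converges to the measure $\mu_{eq}(t_1\omega_1,\ldots,t_m\omega_m,\phi)$ of \cite{H1}.
\end{enumerate}
\end{theorem}

Part (i) is Conjecture~1 of \cite{H2}. Both parts are proved there for toric data satisfying a regularity assumption.

\begin{remark}
Theorems~\ref{thm:Main} and~\ref{thm:Lattice} do not decide whether a given set or lattice is sampling, and we make no attempt to estimate the constants. On compact manifolds Theorem~\ref{thm:Main} leaves open the case of density exactly one. On $\C^n$ we treat only quadratic weights.
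\end{remark}

All three theorems rest on the plurisubharmonicity of the logarithm of a Vandermonde or Gram determinant. If the determinant is large at one configuration and bounded above nearby, then it is large at most nearby configurations. For Theorem~\ref{thm:Main} this shows that a random perturbation behaves well, in a large ball, apart from a small fraction of its points. Multiplication by polynomials of low degree removes these exceptions, and the Lovász local lemma makes the estimate hold in all balls at once. Trading a small loss in degree for stability is an idea we take from \cite{MO,LO}. Submean inequalities for Vandermonde determinants in all variables at once were used by Berman \cite{B}.

Section~\ref{sec:Local} treats the local model. Theorem~\ref{thm:Main} and Corollary~\ref{cor:Count} are proved in Section~\ref{sec:Global}. Sections~\ref{sec:Lattice} and~\ref{sec:Fekete} prove Theorems~\ref{thm:Lattice} and~\ref{thm:Fekete} and can be read independently.

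\section{The local model}\label{sec:Local}

Let $\cP_s$ be the space of polynomials on $\C^n$ of degree less than $s$ in each variable, with the norm for which the monomials $z^\beta/\sqrt{\beta!}$ are orthonormal. Put
$$ |f|_\alpha(z)=|f(z)|e^{-\alpha|z|^2/2},\qquad \Delta_r=\{z:\max_i|z_i|\le r\}. $$
Then $|p|_1\le\|p\|$ everywhere. In Sections~\ref{sec:Local} and~\ref{sec:Global}, $R$ is a large integer and
$$ N=R^{2n}=\dim\cP_{R^2},\qquad d=\lceil R^{2-1/(2n)}\rceil . $$
Constants denoted $C$ or $c$ do not depend on $R$; constants denoted $C_R$ may.

For $x\in\C^n$, let $e_x$ be the functional $p\mapsto p(x)e^{-|x|^2/2}$ on $\cP_{R^2}$. It has norm at most one. Let $G(x_1,\ldots,x_r)\in[0,1]$ be the Gram determinant of $e_{x_1},\ldots,e_{x_r}$. If it is positive, then deleting $x_i$ divides it by the squared distance from $e_{x_i}$ to the span of the other functionals. In particular, deleting a point never decreases $G$.

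We start with one good configuration.

\begin{lemma}\label{lem:Reference}
There is a partition of $\Delta_R$ into $N$ cells of volume $\pi^n$ and diameter at most $C$, and points $a_1,\ldots,a_N$, one in each cell, such that $\log G(a_1,\ldots,a_N)\ge-CN$.
\end{lemma}

\begin{proof}
Let first $n=1$. For $0\le i<R$, cut the annulus between radii $i$ and $i+1$ into $2i+1$ equal sectors. This gives cells $Q_1,\ldots,Q_N$. Choose $a_l\in Q_l$ uniformly and independently, and let $\nu$ be $\pi^{-1}$ times the area measure on $\Delta_R$. By Vandermonde's formula,
\begin{align*}
\E\log G={}&\iint\log|z-w|\,d\nu\,d\nu-\int|z|^2d\nu-\sum_{i<N}\log i!\\
&-\sum_l\iint_{Q_l\times Q_l}\log|z-w|\,d\nu\,d\nu .
\end{align*}
The two integrals on the first line equal $N^2(\frac12\log N-\frac14)$ and $\frac12N^2$. The sum on the first line is $N^2(\frac12\log N-\frac34)+O(N)$, and the last sum is at most $CN$. Hence $\E\log G\ge-CN$, and some choice of points achieves this bound.

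For general $n$, take products of the cells and of the points. The evaluation matrix is then a Kronecker power, so $\log G$ is $nR^{2n-2}$ times its value in one variable.
\end{proof}

Fix $b\ge1$. An \emph{admissible ellipsoid} is the closed unit ball $K$ of a Hermitian norm on $\C^n$ such that $B(0,1/b)\subset K\subset \overline B(0,b)$. Constants may depend on $n$ and $b$. The point of the next lemma is that the loss is only logarithmic in the number of variables.

\begin{lemma}\label{lem:Submean}
Let $\rho\ge b$, and let $y,a\in(\C^n)^M$ satisfy $|a_l-y_l|\le\rho$ for all $l$. Let $u\le0$ be plurisubharmonic on $\prod_l B(y_l,6\rho)$, and let $A>0$ satisfy
$$ A\ge -u(a)\log_2(4M\rho b). $$
If $K$ is admissible and $x_l\in y_l+K$ are independent and uniformly distributed, then $\E(-u(x))\le e^nA$. If $M=1$, then also $\E\, e^{-u(x)/2A}\le C$.
\end{lemma}

\begin{proof}
The function $h(r)=\max_{|\tau|=r}u(y+\tau(a-y))$ is convex in $\log r$, with $h(1)\ge u(a)$ and $h(2)\le0$. Thus $h(r)\ge u(a)\log_2(2/r)$ for $r\le1$. Taking $r=1/(2M\rho b)$, we find $y'$ with $u(y')\ge-A$ and $y'_l-y_l\in\frac1{2M}K$ for all $l$.

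The set $\prod_l\big(y_l'+(1+\frac1{2M})K\big)$ contains $\prod_l(y_l+K)$, and its volume is larger by a factor of at most $e^n$. The mean of $-u\ge0$ over the larger set is at most $-u(y')$. This proves the first claim.

For the second, recall from \cite[Section 4.4]{Ho} that $\int_{B(0,1/2)}e^{-\psi}\le C$ whenever $\psi<1$ is plurisubharmonic in the unit ball and $\psi(0)=0$. Apply this to $(u-u(y'))/2A$ on $B(y',4b)$.
\end{proof}

Here is a special case which we use twice. Let $q\in\cP_d$ satisfy $\max_{\Delta_{2R}}|q|=1$, let $y\in\Delta_{2R}$, and let $x$ be uniform in $y+K$. With $\rho=4\sqrt nR$, Bernstein's growth inequality gives $|q|\le e^{Cd}$ on $B(y,6\rho)$. Applying Lemma~\ref{lem:Submean} to $\log|q|-Cd$ yields
\begin{equation}\label{eq:LowDegree}
\E\log|q(x)|\ge-Cd\log R,\qquad \mathbb P\big(\log|q(x)|<-Ctd\log R\big)\le Ce^{-t}\quad(t>0).
\end{equation}

\begin{proposition}\label{prop:Local}
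There is $\eta=\eta(R)=o(R^2)$ with the following property. Let $|y_l-a_l|\le b$ for $l=1,\ldots,N$, let $K$ be admissible, and let $x_l\in y_l+K$ be independent and uniformly distributed. Then, with probability tending to one as $R\to\infty$, uniformly in $y$ and $K$:
\begin{enumerate}
\item[(S)] every $p\in\cP_{R^2-d}$ satisfies $\max_{\Delta_R}|p|_1\le e^\eta\max_l|p|_1(x_l)$;
\item[(I)] for every $l$ there is $p_l\in\cP_{R^2+d}$ with $p_l(x_i)=0$ for $i\ne l$, $|p_l|_1(x_l)=1$ and $\max_{\Delta_R}|p_l|_1\le e^\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $\eta=C(R^{3/2}+d)\log^3R$.

\paragraph{The determinant.}
The function
$$ u(x)=\log G(x)+\sum_l|x_l-y_l|^2-36b^2N $$
is plurisubharmonic, since $|x_l-y_l|^2-|x_l|^2$ is pluriharmonic. On $\prod_lB(y_l,6b)$ we have $u\le\log G\le0$, and $u(a)\ge-CN$ by Lemma~\ref{lem:Reference}. Lemma~\ref{lem:Submean} gives $\E(-\log G)\le CN\log R$. By Markov's inequality,
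\begin{equation}\label{eq:GoodDet}
G(x_1,\ldots,x_N)\ge e^{-NR}
\end{equation}
outside an event of probability at most $CR^{-1}\log R$.

\paragraph{Discarding points.}
Consider any subfamily of the points with Gram determinant at least $e^{-NR}$. As long as some $e_{x_i}$ is within distance $e^{-R^{3/2}}$ of the span of the other remaining functionals, discard $x_i$. Each step multiplies the Gram determinant by at least $e^{2R^{3/2}}$, and the determinant stays at most one. So at most $\frac12NR^{-1/2}\le\frac12d^n$ points are discarded. Let $J$ be the set of remaining indices. By construction, there are $f_i\in\cP_{R^2}$, $i\in J$, with
\begin{equation}\label{eq:Lagrange}
e_{x_{i'}}(f_i)=\delta_{ii'}\quad(i'\in J),\qquad\|f_i\|\le e^{R^{3/2}}.
\end{equation}

\paragraph{Proof of (S).}
Assume \eqref{eq:GoodDet} and apply the preceding step to all $N$ points. The span of the $f_i$ has codimension less than $d^n$ in $\cP_{R^2}$. If $0\ne p\in\cP_{R^2-d}$, then $p\,\cP_d$ is a subspace of $\cP_{R^2}$ of dimension $d^n$. So there is $q\in\cP_d$, with $\max_{\Delta_{2R}}|q|=1$, such that $pq$ lies in that span. Then $pq=\sum_{i\in J}e_{x_i}(pq)f_i$, and hence
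$$ \|pq\|\le Ne^{R^{3/2}}\max_l|p|_1(x_l). $$
Let $z\in\Delta_R$. The mean of $\log|p|_1$ over $B(z,1)$ is at least $\log|p|_1(z)-\frac12$. By \eqref{eq:LowDegree}, the mean of $\log|q|$ over this ball is at least $-Cd\log R$. Since $|pq|_1\le\|pq\|$, we get $\log|p|_1(z)\le\log\|pq\|+Cd\log R$. This proves (S).

\paragraph{Proof of (I).}
Fix $l$ and condition on the points $x_i$, $i\ne l$. Assume that their Gram determinant is at least $e^{-NR}$, which is the case whenever \eqref{eq:GoodDet} holds. Apply the discarding step to these $N-1$ points. The resulting $J$ and $f_i$ do not depend on $x_l$.

At most $\frac12d^n+1$ indices lie outside $J$, while more than $d^n$ cells lie within distance $C\sqrt d$ of $y_l$. So there is $i\in J$ with $|x_i-y_l|\le\rho:=C\sqrt d$. By a dimension count, there is $q\in\cP_d$, with $\max_{\Delta_{2R}}|q|=1$, which vanishes at $x_i$ and at all the discarded points. The product $qf_i$ vanishes at every $x_{i'}$ with $i'\ne l$, and $|qf_i|_1\le e^{R^{3/2}}$ on $\Delta_R$.

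It remains to bound $qf_i$ from below at $x_l$. The function
$$ u(z)=\log|f_i|_1(z)+\tfrac12|z-y_l|^2-R^{3/2}-18\rho^2 $$
is plurisubharmonic. By \eqref{eq:Lagrange} it satisfies $u\le0$ on $B(y_l,6\rho)$ and $u(x_i)\ge-C(R^{3/2}+d)$. Apply the exponential estimate of Lemma~\ref{lem:Submean} to $u$, and \eqref{eq:LowDegree} to $q$, with $t=\log^2R$. We obtain
$$ \log|qf_i|_1(x_l)\ge-C(R^{3/2}+d)\log^3R $$
outside an event of conditional probability at most $Ce^{-\log^2R}$. A multiple of $qf_i$ then serves as $p_l$. Summing over $l$, we see that (I) fails with probability at most $CR^{-1}\log R+CNe^{-\log^2R}$, which tends to zero.
\end{proof}

The factor $e^\eta$ is absorbed by an arbitrarily small change of weight.

\begin{lemma}\label{lem:Weight}
Fix $\alpha>0$, $\alpha\ne1$. There is $c>0$ such that the following holds for large $R$.
\begin{enumerate}[(i)]
\item Let $\alpha<1$ and assume (S). If $f$ is holomorphic near $\Delta_{R/\sqrt\alpha}$ and $|z|\le R/2$, then
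$$ |f|_\alpha(z)\le C_R\max_l|f|_\alpha(x_l)+e^{-cR^2}\max_{\Delta_{R/\sqrt\alpha}}|f|_\alpha . $$
\item Let $\alpha>1$, let $|x_l|\le R/2$, and let $p_l$ satisfy the last two conditions in (I). The multiple $p$ of $p_l$ with $|p|_\alpha(x_l)=1$ satisfies $|p|_\alpha\le C_R$ for $|z|\le R$, and $|p|_\alpha\le e^{-cR^2}$ for $2R/3\le|z|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume $\max_{\Delta_{R/\sqrt\alpha}}|f|_\alpha=1$. Let $T_i$ truncate the Taylor series in $z_i$ to degree less than $R^2-d$. By Cauchy's estimates, $T_i$ increases the maximum of $|\cdot|_\alpha$ over $\Delta_{R/\sqrt\alpha}$ by a factor of at most $R^2$. Cauchy's estimates on the circle $|z_i|=R/\sqrt\alpha$ also give, for $z\in\Delta_{R+2b}$ and $t=|z_i|/R$,
$$ |f-T_if|_1(z)\le C(\sqrt\alpha\,t)^{R^2-d}e^{R^2(1-t^2)/2}\le C\alpha^{(R^2-d)/2}e^{d/2}. $$
Put $p=T_1\cdots T_nf$. By telescoping, $|f-p|_1\le\alpha^{R^2/2}e^{o(R^2)}$ on $\Delta_{R+2b}$, a set which contains all the $x_l$. Applying (S) to $p$ gives
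$$ |f|_1(z)\le e^\eta\max_l|f|_1(x_l)+\alpha^{R^2/2}e^{o(R^2)}\qquad(z\in\Delta_R). $$
Finally, $|f|_1\le|f|_\alpha$ everywhere, and for $|z|\le R/2$ we have $|f|_\alpha\le e^{(1-\alpha)R^2/8}|f|_1\le\alpha^{-R^2/8}|f|_1$.

(ii) On $\Delta_R$ we have $|p|_\alpha(z)\le\exp\big(\eta-\frac12(\alpha-1)(|z|^2-|x_l|^2)\big)$, and $\eta=o(R^2)$.
\end{proof}

\section{From local to global}\label{sec:Global}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We may discard the bundles satisfying neither density condition. If $D^-_{L_j}>1$, choose $\alpha_j<1$ with $\alpha_j^nD^-_{L_j}>1$. If $D^+_{L_j}<1$, choose $\alpha_j>1$ with $\alpha_j^nD^+_{L_j}<1$. In what follows we first fix $b$, then take $R$ large, and finally take $k$ large depending on $R$. Since the upper density is finite, every ball of radius $1/\sqrt k$ contains at most $C$ points of $\Lambda_k$. The same is true for any $\delta$-perturbation.

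\paragraph{Charts.}
For each $j$ and each $\xi\in X$, choose coordinates $w$ centered at $\xi$ and a frame in which the weight of $L_j$ is $|w|^2+O(|w|^3)$, uniformly in $\xi$. Put $z=\sqrt{k/\alpha_j}\,w$. As $k\to\infty$, the following limits hold uniformly in $\xi$ and on bounded sets in $z$:
\begin{itemize}
\item the weight of $kL_j$ tends to $\alpha_j|z|^2$;
\item $k^n\omega_j^n/n!$ tends to $\alpha_j^n\pi^{-n}dV(z)$;
\item the ball of radius $\delta/\sqrt k$ around a point $y$ tends to $y+K$, where $K$ is an ellipsoid depending on $j$ and $\xi$.
\end{itemize}
All these ellipsoids are admissible if $b$ is large.

\paragraph{Matching.}
Divide the $z$-space into cubes of side $\ell$. By Lemma~\ref{lem:Reference}, each cube contains at most $\pi^{-n}(\ell+C)^{2n}$ of the points $a_l$. A cube contained in $\Delta_R$ contains at least $\pi^{-n}(\ell-C)^{2n}$ of them. To count the points of $\Lambda_k$, choose a radius $r$ for which the ratios in the definition of the density obey the strict bound required of $\alpha_j^nD^\pm_{L_j}$, and average over the centers of the balls. For large $k$, each cube meeting $\Delta_R$ then contains
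$$ \text{at least }\kappa\pi^{-n}(\ell-C)^{2n}\ \text{ if }\alpha_j<1,\qquad \text{at most }\kappa^{-1}\pi^{-n}(\ell+C)^{2n}\ \text{ if }\alpha_j>1 $$
points of $\Lambda_k$, for some fixed $\kappa>1$. Fix a large $\ell$, independent of $R$, and take $b\ge\sqrt{2n}\,\ell$.

If $\alpha_j<1$, we can assign to the $a_l$ distinct members $y_l$ of $\Lambda_k$, with $y_l$ in the same cube as $a_l$. If $\alpha_j>1$, we can label all members of $\Lambda_k$ in cubes contained in $\Delta_R$ as $y_l$, with distinct indices $l$ and with $y_l$ in the same cube as $a_l$. In this second case we put $y_l=a_l$ for the unused indices, and call these indices auxiliary. In both cases $|y_l-a_l|\le b$.

\paragraph{Choice of the perturbation.}
Move the members of $\Lambda_k$ independently, each to a uniformly distributed point of the ball of radius $\delta/\sqrt k$ around it. If $\alpha_j<1$, call the chart $(j,\xi)$ \emph{good} when (S) holds for the moved points. If $\alpha_j>1$, call it good when (I) holds with $i$ and $l$ restricted to the non-auxiliary indices.

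For fixed $R$, the joint law of the points involved differs by $o(1)$ in total variation, as $k\to\infty$, from the law in Proposition~\ref{prop:Local}. Auxiliary points may be randomized separately. So the probability that a chart is bad is as small as we wish if $R$, and then $k$, is large.

Let $\Xi\subset X$ be a maximal $cR/\sqrt k$-separated set. For small $c$, and for each $j$, the \emph{cores} $\{|z|<R/3\}$ of the charts $(j,\xi)$, $\xi\in\Xi$, cover $X$. Whether $(j,\xi)$ is good depends only on the members of $\Lambda_k$ in $U_\xi=B(\xi,CR/\sqrt k)$. Each $U_\xi$ meets a number of the others which is bounded independently of $R$ and $k$. Thus each bad event is independent of all but at most $M$ of the others, taken jointly, with $M$ independent of $R$ and $k$.

The Lovász local lemma \cite[Chapter 5]{AS} states that, in this situation, all the bad events are avoided with positive probability if each has probability at most $1/(e(M+1))$. So for large $R$ and $k$ there is a perturbation $\Lambda_k'$ for which all the charts $(j,\xi)$, $\xi\in\Xi$, are good.

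\paragraph{Sampling.}
Let $\alpha_j<1$ and $s\in H^0(X,kL_j)$. The submean inequality
$$ |s(x)|^2\le Ck^n\int_{B(x,1/\sqrt k)}|s|^2 $$
gives the upper sampling bound. Together with Lemma~\ref{lem:Weight}(i), it shows that for $x$ in the core of $(j,\xi)$,
$$ |s(x)|^2\le C_R\sum_{\lambda\in\Lambda_k'\cap U_\xi}|s(\lambda)|^2+Ce^{-2cR^2}k^n\int_{U_\xi}|s|^2, $$
provided the constant defining $U_\xi$ was chosen large enough. Integrate over the core and sum over $\xi\in\Xi$ to get
$$ \|s\|^2_{L^2}\le C_Rk^{-n}\sum_{\lambda\in\Lambda_k'}|s(\lambda)|^2+CR^{2n}e^{-2cR^2}\|s\|_{L^2}^2 . $$
For large $R$ the last term can be absorbed in the left hand side.

\paragraph{Interpolation.}
Let $\alpha_j>1$ and $\lambda\in\Lambda_k'$. Choose a chart whose core contains $\lambda$. Multiply the polynomial of Lemma~\ref{lem:Weight}(ii) by a cutoff function with bounded gradient which equals one on $\{|z|\le2R/3\}$ and is supported in $\{|z|<3R/4\}$. Every point of $\Lambda_k'$ in this support is one of the labelled points. After normalization we obtain a smooth section $\sigma_\lambda$ of $kL_j$, supported in $B(\lambda,CR/\sqrt k)$, such that
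$$ |\sigma_\lambda(\lambda)|=1,\qquad \sigma_\lambda=0\text{ on }\Lambda_k'\setminus\{\lambda\},\qquad|\sigma_\lambda|\le C_R,\qquad|\bar\partial\sigma_\lambda|\le C\sqrt k\,e^{-cR^2}. $$

Given values $v=(v_\lambda)$, let $\sigma$ be the linear combination of the $\sigma_\lambda$ which takes these values. At most $CR^{2n}$ of the supports meet any given ball of radius $1/\sqrt k$. Hence, with $|v|^2=\sum|v_\lambda|^2$,
$$ \|\sigma\|^2_{L^2}\le C_Rk^{-n}|v|^2,\qquad\|\bar\partial\sigma\|^2_{L^2}\le CR^{4n}e^{-2cR^2}k^{1-n}|v|^2 . $$
Hörmander's estimate gives $u$ with $\bar\partial u=\bar\partial\sigma$ and $\|u\|_{L^2}^2\le Ck^{-1}\|\bar\partial\sigma\|_{L^2}^2$. The Bochner--Martinelli formula in a rescaled chart gives
$$ |u(\lambda)|^2\le Ck^n\int_{B(\lambda,1/\sqrt k)}|u|^2+Ck^{-1}\sup_{B(\lambda,1/\sqrt k)}|\bar\partial\sigma|^2 . $$
Summing over $\lambda$, we find $\sum|u(\lambda)|^2\le CR^{4n}e^{-2cR^2}|v|^2\le\frac14|v|^2$ for large $R$. So the holomorphic section $\sigma-u$ has squared norm at most $C_Rk^{-n}|v|^2$, and its values differ from $v$ by at most $|v|/2$ in $\ell^2$. Iterating, we interpolate $v$ exactly, with a bound independent of $k$.

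\paragraph{The flat case.}
Here the charts are affine maps, and the frames account for the fact that $A(\xi+w)-A(w)$ is pluriharmonic. The three limits above become identities. The only other change is that $\Xi$ is infinite. The local lemma shows that any finite number of charts can be made good. Goodness is a closed condition on the compact product of the closed $\delta$-balls, so all charts can be made good at once. The remaining estimates hold as written, with $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Count}]
Fix $\epsilon>0$. Divide $X$ into finitely many small pieces with piecewise smooth boundary, each contained in a chart where the forms $\omega_j^n$ have nearly constant densities. In each piece take the points of a cubic lattice whose mesh is a suitable constant times $1/\sqrt k$. We obtain an array with $D^-_{L_j}>1$ for all $j$ and
$$ \#\Lambda_k\le(1+\epsilon)\frac{k^n}{n!}\int_X\max_j\omega_j^n $$
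for large $k$. Theorem~\ref{thm:Main} makes it sampling for all $j$.

Conversely, an array which is sampling for all $j$ has $D^-_{L_j}\ge1$ for all $j$ by \cite{LO}. On each piece, use this for an index $j$ which nearly attains the maximum, and average over small balls. This gives the opposite inequality. The statement on interpolation is proved in the same way.
\end{proof}

\section{Lattices}\label{sec:Lattice}

For lattices we vary the Gaussian instead of the points. For $Z$ in the Siegel upper half space $\mathcal H_n$, put $g_Z(t)=e^{\pi it\cdot Zt}$, so that $g=g_{iI}$. We use the following known facts. Here $\Gamma=T\Z^{2n}$, and $\Gamma^\circ$ is the symplectic dual lattice, whose covolume is the reciprocal of that of $\Gamma$.

\begin{enumerate}[(a)]
\item The system $\{W(\gamma)g\}_{\gamma\in\Gamma}$ is a Riesz sequence if and only if no nonzero bounded sequence satisfies $\sum c_\gamma W(\gamma)g=0$ in the sense of tempered distributions. It is a Riesz sequence if and only if $\{W(\gamma)g\}_{\gamma\in\Gamma^\circ}$ is a frame \cite{G}.
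\item The set of $T$ giving a Riesz sequence is open \cite{FK}. It contains $tI$ for $t>1$, by the one-variable theorem \cite{SW} and tensor products.
\item For $S\in \mathrm{Sp}(2n,\R)$ there is a unitary operator $U_S$ with $U_SW(\gamma)U_S^{-1}=W(S\gamma)$ up to unimodular factors. Moreover $U_S^{-1}g$ is a nonzero multiple of $g_{Z(S)}$, where $S\mapsto Z(S)$ is a submersion onto $\mathcal H_n$ \cite[Chapter 4]{F}.
\item The group $\mathrm{Sp}(2n,\R)$ acts ergodically on $\mathrm{SL}(2n,\R)/\mathrm{SL}(2n,\Z)$. This is a case of Moore's theorem \cite[Section 2.2]{Zi}.
\end{enumerate}

Ergodicity was used in a similar way by Entov and Verbitsky \cite{EV} for symplectic packings of tori.

Let $F_r=T\{0,\ldots,2^r-1\}^{2n}$ and
$$ \Phi_r(T,Z)=\frac1{\#F_r}\log\det\big(\langle W(\gamma)g_Z,W(\gamma')g_Z\rangle\big)_{\gamma,\gamma'\in F_r}. $$
The determinant is the squared norm of a wedge product which depends holomorphically on $Z$. So $\Phi_r$ is plurisubharmonic in $Z$. The set $F_{r+1}$ is a disjoint union of translates of $F_r$, and translations preserve the Gram determinant. Fischer's inequality therefore gives $\Phi_{r+1}\le\Phi_r$. The limit $\Phi(T,Z)$, which is a logarithmic Fuglede--Kadison determinant, is thus plurisubharmonic in $Z$ or identically $-\infty$.

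\begin{lemma}\label{lem:Injective}
If $\Phi(T,iI)>-\infty$, then the bounded operator $\mathcal S:\ell^2(\Gamma)\to L^2(\R^n)$, $\mathcal Sc=\sum c_\gamma W(\gamma)g$, is injective.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\ker\mathcal S$. The kernel is invariant under the translations of $\Gamma$, twisted by unimodular factors. Hence $|\Pi(\gamma,\gamma')|$ depends only on $\gamma-\gamma'$, and all diagonal entries equal $\kappa=\sum_\gamma|\Pi(0,\gamma)|^2$. Suppose $\kappa>0$.

The compression $B$ of $\Pi$ to $\ell^2(F_r)$ satisfies $0\le B\le1$, $\tr B=\kappa\,\#F_r$ and $\tr(B-B^2)=o(\#F_r)$. So for each $\epsilon\in(0,1)$ it has at least $(\kappa-o(1))\#F_r$ eigenvalues in $[1-\epsilon,1]$. For $c$ in the span of the corresponding eigenvectors,
$$ \|\mathcal Sc\|^2\le\|\mathcal S\|^2\|c-\Pi c\|^2\le\epsilon\|\mathcal S\|^2\|c\|^2 . $$
By the min-max principle, $\Phi(T,iI)\le\log\|\mathcal S\|^2+\kappa\log\epsilon$. Letting $\epsilon\to0$ gives a contradiction.
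\end{proof}

\begin{lemma}\label{lem:Generic}
Let $v>1$. Then $\Phi(T,iI)>-\infty$ for almost every $T$ with $\det T=v$.
\end{lemma}

\begin{proof}
Consider the set of $T$ with $\det T=v$ such that $ST$ gives a Riesz sequence for some $S\in\mathrm{Sp}(2n,\R)$. By (b) it is open and nonempty. It is invariant under $\mathrm{Sp}(2n,\R)$ on the left and $\mathrm{SL}(2n,\Z)$ on the right, so it has full measure by (d).

Fix $T$ in this set. By (c), $\Phi(ST,iI)$ is finite exactly when $\Phi(T,Z(S))$ is, and it is finite for a Riesz sequence. So $\Phi(T,\cdot)$ is not identically $-\infty$. Being plurisubharmonic, it is finite almost everywhere. Hence $\Phi(ST,iI)>-\infty$ for almost every $S$. The lemma follows from Fubini's theorem and the invariance of Haar measure under $T\mapsto ST$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lattice}]
Let $v>1$, and fix $t<1$ with $t^{2n}v>1$. By Lemmas~\ref{lem:Injective} and~\ref{lem:Generic}, for almost every $\Gamma$ of covolume $v$ the operator $\mathcal S$ of the lattice $t\Gamma$ is injective. Fix such a $\Gamma$, and suppose that $\sum c_\gamma W(\gamma)g=0$ with $c$ bounded.

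Pair this relation with the Hermite functions, and view $\Gamma$ in $\C^n$ through the Bargmann transform. We obtain $\tilde c$, with $|\tilde c_\gamma|=|c_\gamma|$, such that
$$ \sum_{\gamma\in\Gamma}\tilde c_\gamma\,p(\gamma)e^{-|\gamma|^2/2}=0 $$
for all polynomials $p$. The sequence $c'_\gamma=\tilde c_\gamma e^{-(1-t^2)|\gamma|^2/2}$ lies in $\ell^2$ and satisfies $\sum c'_\gamma\,p(t\gamma)e^{-|t\gamma|^2/2}=0$ for all $p$. Since polynomials are dense in the Fock space, this is a square summable linear relation for the system over $t\Gamma$. Hence $c'=0$ and $c=0$. By (a), the system over $\Gamma$ is a Riesz sequence.

The case $v<1$ follows from the duality in (a), since $\Gamma\mapsto\Gamma^\circ$ preserves null sets.
\end{proof}

\section{Mutual Fekete sequences}\label{sec:Fekete}

From now on $N$ again denotes $\max_jN_j$. Since only the leading order of the determinants matters here, it is enough to perturb the points at a macroscopic scale.

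\begin{proof}[Proof of Theorem~\ref{thm:Fekete}, Part (i)]
Necessity follows from \cite{BBWN}, as noted in \cite{H2}. Assume that all the equilibrium measures equal $\mu$.

Fix a small $\rho>0$. In finitely many charts, convolve with a smooth radial kernel of radius $\rho$, and combine these operators by a partition of unity. This gives a Markov kernel $\mathcal K(x,dy)$ with smooth density, supported where $d(x,y)\le C\rho$. For each $j$ and each $\omega_j$-plurisubharmonic function $u$,
\begin{equation}\label{eq:Kernel}
\mathcal Ku\ge u-C\rho^2,\qquad \mathcal Ku\text{ is Lipschitz with constant }A_\rho,
\end{equation}
where $C$ and $A_\rho$ do not depend on $u$. The first property is the submean inequality. The second holds because $\mathcal K$ preserves constants and the functions $u-\sup u$ are bounded in $L^1$.

Given $P=(x_l)$, let $Y_P$ be the random configuration whose points are independent with laws $\mathcal K(x_l,\cdot)$. Put $\tilde V_j(P)=\E\,V_j(Y_P)$, which is finite. The function $NV_j$ is $\omega_j$-plurisubharmonic in each variable, and remains so after averaging over other variables. Applying \eqref{eq:Kernel} one variable at a time gives
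$$ \tilde V_j\ge V_j-C\rho^2,\qquad|\tilde V_j(P)-\tilde V_j(P')|\le\frac{A_\rho}N\sum_{l\le N_j}d(x_l,x_l'). $$

Take any $P_k$ with $\delta_{P_k}\to\mu$, and let $Q_k$ maximize $V_j(P)-\int\psi_j\delta_P$. Then $\delta_{Q_k}\to\mu$ by \cite{BBWN}. So the first $N_j$ points of $P_k$ and of $Q_k$ can be matched with total distance $o(N)$. Since $\tilde V_j$ is symmetric in these variables,
$$ \tilde V_j(P_k)\ge\tilde V_j(Q_k)-o(1)\ge V_j(Q_k)-C\rho^2-o(1). $$
By uniform continuity of $\psi_j$, the expected amount by which $Y_{P_k}$ fails to maximize $V_j-\int\psi_j\delta_P$ is therefore at most $\epsilon(\rho)+o(1)$, where $\epsilon(\rho)\to0$ as $\rho\to0$.

These $m$ deficits are nonnegative. Hence some realization of $Y_{P_k}$ makes all of them at most $m\epsilon(\rho)+o(1)$. Letting $\rho\to0$ slowly with $k$ gives the required sequence.
\end{proof}

Let $\theta_j=t_j\omega_j$. By \cite[Theorem 1]{H1} there are $\phi_j\in\mathcal E_1(\theta_j)$ whose normalized Monge--Ampère measures all equal $\mu_{eq}$, such that
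\begin{equation}\label{eq:Extremal}
\sum_j\phi_j\le\phi\ \text{ on }X,\qquad\sum_j\phi_j=\phi\ \text{ on }\supp\mu_{eq}.
\end{equation}
Their continuity is shown in \cite{H1} under an additional assumption on $\phi$. We need it in general.

\begin{lemma}\label{lem:Continuity}
For every $\phi\in C(X)$, the extremal potentials $\phi_j$ are continuous.
\end{lemma}

\begin{proof}
On $E=\supp\mu_{eq}$ the upper semicontinuous functions $\phi_j$ have a continuous sum. So each $\phi_j|_E$ is finite and continuous. By the Katětov--Tong insertion theorem, there is $\chi\in C(X)$ with $\chi\ge\phi_j$ on $X$ and $\chi=\phi_j$ on $E$.

The largest $\theta_j$-plurisubharmonic minorant $u$ of $\chi$ is continuous. It satisfies $u\ge\phi_j$ on $X$ and $u\le\phi_j$ on $E$. The domination principle \cite[Chapter 10]{GZ} states that a $\theta_j$-plurisubharmonic function which is at most $\phi_j\in\mathcal E_1(\theta_j)$ almost everywhere for $(\theta_j+dd^c\phi_j)^n$ is at most $\phi_j$ everywhere. Thus $\phi_j=u$.
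\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Fekete}, Part (ii)]
By Lemma~\ref{lem:Continuity}, $\psi_j=\phi_j/t_j$ is continuous and $\omega_j$-plurisubharmonic. So the equilibrium measure of $(\omega_j,\psi_j)$ is $\mu_{eq}$ for every $j$. Write
$$ \sum_jt_jV_j(P)-\int\phi\,\delta_P=\sum_jt_j\Big(V_j(P)-\int\psi_j\,\delta_P\Big)-\int\Big(\phi-\sum_j\phi_j\Big)\delta_P . $$
The last integral is nonnegative by \eqref{eq:Extremal}. Along the sequence given by Part (i), each term of the sum on the right is maximal up to $o(1)$. Along the same sequence the last integral tends to $\int(\phi-\sum\phi_j)\,\mu_{eq}=0$.

It follows that any sequence which maximizes the left hand side up to $o(1)$ is asymptotically Fekete for every $(L_j,\psi_j)$. By \cite{BBWN}, its empirical measures converge to $\mu_{eq}$.
\end{proof}

\begin{thebibliography}{GHOR}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, Wiley.

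\bibitem[B]{B} R. J. Berman, Large deviations for Gibbs measures with singular Hamiltonians and emergence of Kähler--Einstein metrics, \emph{Comm. Math. Phys.} 354 (2017).

\bibitem[BBWN]{BBWN} R. J. Berman, S. Boucksom and D. Witt Nyström, Fekete points and convergence towards equilibrium measures on complex manifolds, \emph{Acta Math.} 207 (2011).

\bibitem[BO]{BO} B. Berndtsson and J. Ortega-Cerdà, On interpolation and sampling in Hilbert spaces of analytic functions, \emph{J. Reine Angew. Math.} 464 (1995).

\bibitem[EV]{EV} M. Entov and M. Verbitsky, Unobstructed symplectic packing by ellipsoids for tori and hyperkähler manifolds, \emph{Selecta Math.} 24 (2018).

\bibitem[F]{F} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem[FK]{FK} H. G. Feichtinger and N. Kaiblinger, Varying the time-frequency lattice of Gabor frames, \emph{Trans. Amer. Math. Soc.} 356 (2004).

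\bibitem[G]{G} K. Gröchenig, Gabor frames without inequalities, \emph{Int. Math. Res. Not.} (2007).

\bibitem[GHOR]{GHOR} K. Gröchenig, A. Haimi, J. Ortega-Cerdà and J. L. Romero, Strict density inequalities for sampling and interpolation in weighted spaces of holomorphic functions, \emph{J. Funct. Anal.} 277 (2019).

\bibitem[GL]{GL} K. Gröchenig and Yu. Lyubarskii, Sampling of entire functions of several complex variables on a lattice and multivariate Gabor frames, \emph{Complex Var. Elliptic Equ.} 65 (2020).

\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, \emph{Degenerate Complex Monge--Ampère Equations}, European Mathematical Society, 2017.

\bibitem[H1]{H1} J. Hultgren, Extremal potentials and equilibrium measures associated to collections of Kähler classes, arXiv preprint, June 2021.

\bibitem[H2]{H2} J. Hultgren, Mutual asymptotic Fekete sequences, arXiv:2106.04613.

\bibitem[Hö]{Ho} L. Hörmander, \emph{An Introduction to Complex Analysis in Several Variables}, third edition, North-Holland, 1990.

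\bibitem[Li]{Li} N. Lindholm, Sampling in weighted $L^p$ spaces of entire functions in $\C^n$ and estimates of the Bergman kernel, \emph{J. Funct. Anal.} 182 (2001).

\bibitem[LO]{LO} N. Lev and J. Ortega-Cerdà, Equidistribution estimates for Fekete points on complex manifolds, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem[LW]{LW} F. Luef and X. Wang, Gaussian Gabor frames, Seshadri constants and generalized Buser--Sarnak invariants, \emph{Geom. Funct. Anal.} 33 (2023).

\bibitem[Ly]{Ly} Yu. Lyubarskii, Frames in the Bargmann space of entire functions, \emph{Adv. Soviet Math.} 11 (1992).

\bibitem[MO]{MO} J. Marzo and J. Ortega-Cerdà, Equidistribution of Fekete points on the sphere, \emph{Constr. Approx.} 32 (2010).

\bibitem[S]{S} K. Seip, Density theorems for sampling and interpolation in the Bargmann--Fock space I, \emph{J. Reine Angew. Math.} 429 (1992).

\bibitem[SW]{SW} K. Seip and R. Wallstén, Density theorems for sampling and interpolation in the Bargmann--Fock space II, \emph{J. Reine Angew. Math.} 429 (1992).

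\bibitem[Zi]{Zi} R. J. Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkhäuser, 1984.

\end{thebibliography}

\end{document}
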